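# A sharp Bishop inequality for manifolds with uniformly convex boundary, in dimensions up to seven

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M^n$ be a compact manifold with nonnegative Ricci curvature whose boundary has principal curvatures at least $1$. X. Wang conjectured that $|\partial M|\le|\mathbb S^{n-1}|$, which was known only for $n\le3$. We prove the conjecture for $4\le n\le7$. We also prove $|M|\le|\mathbb B^n|$ in these dimensions, and show that equality in either bound characterizes the Euclidean unit ball. In every dimension we prove the conjecture up to a factor $n^{5/2}$, together with the dimension-free bound $\operatorname{diam}M\le\sqrt2\,\pi$.

## 1. Introduction

Let $(M^n,g)$ be a complete connected Riemannian manifold with nonempty smooth boundary $\Sigma$ and outward unit normal $\nu$. Write $\mathrm{II}(X,Y)=\langle\nabla_X\nu,Y\rangle$ and $H=\operatorname{tr}\mathrm{II}$.

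If $\mathrm{Ric}\ge0$ and $H\ge n-1$, the inradius of $M$ is at most $1$. For compact $M$, equality holds only for the unit ball $\mathbb B^n$ (Kasue [4], Li [5]). These hypotheses bound neither diameter nor volume, as products of a disc with a large flat torus show. Li conjectured that the stronger hypotheses
$$\mathrm{Ric}\ge0,\qquad \mathrm{II}\ge g|_\Sigma \tag{1.1}$$
force compactness. Yan and Zhu [13] proved this in 2026, so we assume from now on that $M$ is compact. Fujitani [1] gave a second proof, with the bound
$$\operatorname{diam}M\le\sqrt{2(n+1)(n+2)/(n-1)}. \tag{1.2}$$

The sharp question is whether the ball is the largest manifold satisfying (1.1), as the sphere is in Bishop's theorem.

**Conjecture** (Wang [10, Conjecture 2]). If (1.1) holds, then $|\Sigma|\le|\mathbb S^{n-1}|$.

For $n=2$ this follows from Gauss–Bonnet. Wang proved it for $n=3$, using Hersch's eigenvalue inequality on the two-sphere. He also observed that it follows from the Gauss equation when the sectional curvature is nonnegative. Under (1.1) it has remained open for all $n\ge4$; see the recent account in [12].

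Wang's proposed route was a Liouville theorem for a nonlinear Neumann problem. That theorem would imply Escobar's conjectured Steklov bound, which is now known to be false [2, 9]; see also [3].

**Theorem A.** *Let $4\le n\le7$ and assume (1.1). Then*
$$|\Sigma|\le|\mathbb S^{n-1}|\qquad\text{and}\qquad |M|\le|\mathbb B^n|.$$
*Equality holds in either inequality if and only if $M$ is isometric to $\mathbb B^n$.*

Applying this to the universal cover, which is compact by [13], gives $|\pi_1(M)|\le|\mathbb S^{n-1}|/|\Sigma|$.

**Theorem B.** *In every dimension $n\ge2$, (1.1) implies*
$$\operatorname{diam}M\le\sqrt2\,\pi,\qquad |\Sigma|\le n^{5/2}|\mathbb S^{n-1}|,\qquad |M|\le n^{5/2}|\mathbb B^n|.$$

The diameter bound improves (1.2) for every $n$. The area bound says that the area radius of $\Sigma$ is at most $1+O(n^{-1}\log n)$. We do not prove the sharp conjecture for $n\ge8$; Remark 4.3 shows where our construction stops.

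**Method.** The hypotheses give no pointwise lower bound on the Ricci curvature of $\Sigma$, so we work with minimizing chords through $M$. Laplacian comparison gives one integral inequality for their lengths and angles, and Jacobian comparison gives another. Xia and Zheng [12, §5] use such a pair of inequalities in dimension three, for the distance from an isoperimetric region. The main new step here is to integrate over both endpoints of the chord, with weights chosen to produce a pointwise inequality that is an equality on every chord of the ball.

Throughout, $m=n-1$. Besides standard comparison geometry, we use three known consequences of (1.1):

* $\Sigma$ is connected [5, Lemma 2.1].
* $n|M|\le\int_\Sigma m/H\le|\Sigma|$ (Ros [7]).
* The first nonzero eigenvalue of $\Sigma$ satisfies $\lambda_1(\Sigma)\ge m$, with equality only if $M$ is isometric to $\mathbb B^n$ (Xia [11]).

By Ros's inequality, the statements about $|M|$ in both theorems follow from those about $|\Sigma|$.

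## 2. Two inequalities on the boundary

To treat both theorems together, let $\tilde g=V^2g$. We assume that $V>0$ is smooth, that $V$ equals a constant $\sigma$ on $\Sigma$, and that $\Sigma$ is strictly convex for $\tilde g$. For Theorem A we only need $V\equiv1$. Gradients, Laplacians and measures refer to $g$.

By strict convexity, any two points are joined by a minimizing $\tilde g$-geodesic whose interior avoids $\Sigma$. A *chord* is a $\tilde g$-geodesic with endpoints on $\Sigma$ and interior in $M\setminus\Sigma$. We parametrize geodesics by a time $\tau$ for which $|\gamma'|_g=V$.

There is a constant $a_0>0$ such that every chord of $\tilde g$-length $\ell$ satisfies, at both endpoints,
$$|\langle\gamma',\nu\rangle|\ge a_0\min(\ell,1). \tag{2.1}$$
To see this, let $\delta$ be the $\tilde g$-distance to $\Sigma$. On a collar of some width $\delta_0$, the function $f=-\delta+\delta^2/2$ is nonpositive and has $\tilde g$-Hessian at least $2a\tilde g$, for some $a>0$. Follow the chord from an endpoint for length $s=\min(\ell,\delta_0)$. If $c$ is the cosine of its angle with the inward normal, then $0\ge f\ge-cs+as^2$. This gives (2.1).

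Fix $x\in\Sigma$ and put $S=d_{\tilde g}(x,\cdot)$. Let $\gamma$ be a minimizing chord from $x$ to $y\ne x$, and let $p_\varepsilon$ be its point at $\tilde g$-distance $\varepsilon$ from $x$, where $0<\varepsilon<S(y)$. Then $p_\varepsilon$ and $y$ are not conjugate. By transversality, nearby geodesics from $p_\varepsilon$ to points of $M$ near $y$ stay in $M$. Their lengths, plus $\varepsilon$, define a smooth function $S_{y,\varepsilon}$ near $y$ with
$$S_{y,\varepsilon}\ge S,\qquad S_{y,\varepsilon}(y)=S(y),\qquad|\nabla S_{y,\varepsilon}|=V.$$

Taking $p_\varepsilon$ at a small fixed distance from $y$ gives locally uniform Hessian bounds for these upper supports. Hence $S|_\Sigma$ is locally semiconcave on $\Sigma\setminus\{x\}$. Where it is differentiable, put
$$T=\nabla^\Sigma S,\qquad w=\sqrt{\sigma^2-|T|^2}.$$
Every minimizing chord to such a point has final velocity $T+w\nu$. Thus the minimizing chord from $x$ to $y$ is unique for almost every $y$.

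**Lemma 2.1.** *Assume $\mathrm{II}\ge g|_\Sigma$. Let $b$ be a locally bounded measurable function on $\Sigma\setminus\{x\}$ with $\limsup_{\varepsilon\to0}\Delta S_{y,\varepsilon}(y)\le b(y)$ almost everywhere. Then, in the sense of distributions on $\Sigma\setminus\{x\}$,*
$$\operatorname{div}_\Sigma\frac Tw\le\frac bw-(m-1)-\frac{\sigma^2+V\partial_\nu V}{w^2}. \tag{2.2}$$

*Proof.* First let $f$ be smooth with $|\nabla f|=V$. On $\Sigma$ write $\nabla f=T+w\nu$, and suppose $w>0$. The form $\nabla^2f(\nabla f,\cdot)=V\,dV$ vanishes on $T\Sigma$. Evaluating it on $T$ and on $\nu$ gives
$$\nabla^2f(\nu,\nu)=\frac{V\partial_\nu V}{w}+\frac{\nabla^2f(T,T)}{w^2}.$$
We also have
$$\Delta f=\Delta_\Sigma f+Hw+\nabla^2f(\nu,\nu),\qquad \nabla^2f(T,T)=\nabla_\Sigma^2f(T,T)+w\,\mathrm{II}(T,T),$$
and
$$\operatorname{div}_\Sigma\frac Tw=\frac{\Delta_\Sigma f}{w}+\frac{\nabla^2_\Sigma f(T,T)}{w^3}. \tag{2.3}$$
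Using $H\ge m$ and $\mathrm{II}(T,T)\ge\sigma^2-w^2$, we obtain
$$\begin{aligned}\Delta f&=w\operatorname{div}_\Sigma\frac Tw+Hw+\frac{\mathrm{II}(T,T)+V\partial_\nu V}{w}\\&\ge w\operatorname{div}_\Sigma\frac Tw+(m-1)w+\frac{\sigma^2+V\partial_\nu V}{w}.\end{aligned}$$

Apply this to $f=S_{y,\varepsilon}$. The right side of (2.3) is monotone in $\nabla^2_\Sigma f$. So (2.2) holds pointwise wherever $S|_\Sigma$ is twice differentiable, which is almost everywhere.

Now mollify $S|_\Sigma$ in a chart away from $x$. By semiconcavity, the mollified Hessians are uniformly bounded above, and the first and second derivatives converge almost everywhere. By (2.1), the norms of the gradients stay uniformly below $\sigma$. The expressions (2.3) for the mollifications are therefore uniformly bounded above and converge almost everywhere. Multiplying by a nonnegative test function and applying Fatou's lemma proves (2.2) in distributions. ∎

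Let $\mathbb S_x^+$ be the hemisphere of inward unit vectors at $x$. Let $\Omega_x\subset\mathbb S_x^+$ be the set of initial directions of minimizing chords, and let $v_y$ be the direction of the minimizing chord to $y$. Write $j(\tau,v)$ for the Jacobian of $(\tau,v)\mapsto\gamma_v(\tau)$, and $j(v)$ for its value at the end of the chord.

**Lemma 2.2.** *For every Borel function $f\ge0$ on $\Omega_x$,*
$$\int_\Sigma f(v_y)\,w(y)\,dy\le\int_{\Omega_x}f(v)\,j(v)\,dv.$$

*Proof.* By transversality, the map sending $v$ to the other endpoint of its chord is smooth on an open set containing $\Omega_x$. Its Jacobian is $j(v)/\langle\gamma_v',\nu\rangle$, and it maps $\Omega_x$ onto $\Sigma\setminus\{x\}$. Apply the area formula. ∎

## 3. Proof of Theorem A

For a function $\chi$ on $(0,\infty)$, and for $t>0$ and $0<c\le1$, define
$$G(t,c)=\chi(t)\Big(m-1+\frac1{c^2}-\frac m{2tc}\Big)-\frac{\chi'(t)}2\Big(\frac1c-c\Big). \tag{3.1}$$
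The following proposition is proved in Section 4.

**Proposition 3.1.** *Let $3\le m\le6$. There are a constant $\lambda>0$, a positive function $\kappa\in C[0,1]$, and a positive function $\chi\in C^1(0,\infty)$ with the following properties. As $t\to0$, we have $\chi=O(t^{3-m})$ and $\chi'=O(t^{2-m})$. For all $t>0$ and $c_1,c_2\in(0,1]$,*
$$G(t,c_1)+G(t,c_2)+\frac{c_2\kappa(c_1)+c_1\kappa(c_2)}{t^m}\ge2\lambda, \tag{3.2}$$
*with equality when $c_1=c_2=t$.*

For example, when $n=4$ one can take $\lambda=1$, $\chi=\frac12$ and $\kappa=\frac14$, because then
$$G(t,c)+\frac c{4t^3}-1=\frac{(c-t)^2(c+2t)}{4t^3c^2}.$$

**The inequality.** Take $V\equiv1$. Almost every pair $(x,y)\in\Sigma\times\Sigma$ is joined by a unique minimizing chord $\gamma$. Put
$$t=\tfrac12d(x,y),\qquad c_1=-\langle\gamma',\nu(x)\rangle,\qquad c_2=\langle\gamma',\nu(y)\rangle.$$

Fix $x$. By Laplacian comparison, Lemma 2.1 applies with $b=m/(2t)$ and $w=c_2$. Testing (2.2) against $\chi(t)$ and using $|T|^2=1-c_2^2$ gives
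$$\int_\Sigma G(t,c_2)\,dy\le0. \tag{3.3}$$
The singularity at $x$ contributes nothing. Indeed, $1/c_2=O(1/t)$ by (2.1), so $G=O(t^{1-m})$ is integrable, uniformly in $x$. A cutoff at scale $\varepsilon$ produces an error of order $\varepsilon^m\varepsilon^{3-m}\varepsilon^{-2}=\varepsilon$.

Bishop's comparison gives $j(v)\le(2t)^m$ on $\Omega_x$. By Lemma 2.2,
$$\int_\Sigma\frac{c_2\kappa(c_1)}{t^m}\,dy\le2^m\int_{\mathbb S_x^+}\kappa(-\langle v,\nu\rangle)\,dv=:K. \tag{3.4}$$
The constant $K$ does not depend on $x$ or on $M$.

Both inequalities also hold with $x$ and $y$ exchanged. Integrating (3.2) over $\Sigma\times\Sigma$ therefore gives
$$2\lambda|\Sigma|^2\le2K|\Sigma|.$$
On the unit ball $c_1=c_2=t$, and (3.2), (3.3) and (3.4) are all equalities. Hence $K=\lambda|\mathbb S^m|$, and $|\Sigma|\le|\mathbb S^m|$.

**Rigidity.** Suppose $|\Sigma|=|\mathbb S^m|$. Then (3.4) is an equality for almost every $x$. Since $\kappa>0$, almost every $v\in\mathbb S_x^+$ belongs to $\Omega_x$ and satisfies $j(v)=(2t)^m$. Equality in Bishop's comparison forces $R(\cdot,\gamma_v')\gamma_v'=0$ along $\gamma_v$.

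By continuity, $R(\cdot,v)v=0$ for all $x\in\Sigma$ and $v\in T_xM$. So the curvature tensor of $M$ vanishes along $\Sigma$, and the Gauss equation gives $\sec_\Sigma\ge1$. Since $\Sigma$ is connected and has volume $|\mathbb S^m|$, it is the round unit sphere. Thus $\lambda_1(\Sigma)=m$, and Xia's theorem shows that $M$ is isometric to $\mathbb B^n$. ∎

## 4. Proof of Proposition 3.1

### 4.1. The weights

Requiring (3.2) to be an equality to first order along $c_1=c_2=t$ leads to the equation
$$\mathcal J\xi:=(1-t^2)\xi''+\Big(\frac4t-(m+4)t\Big)\xi'-4m\xi=-2m\lambda t^{m-3}. \tag{4.1}$$
Here $\lambda>0$ is a normalization that we may choose freely.

Write $\|\cdot\|$ for the supremum norm on $[0,1]$. If $f\in C^2[0,1]$ and $f'(0)=0$, then
$$\|f\|\le\frac{\|\mathcal Jf\|}{4m}. \tag{4.2}$$
Indeed, $\mathcal Jf\le-4mf$ at a maximum point of $f$, and the same applies to $-f$. This includes the endpoints, where $\mathcal Jf(0)=5f''(0)-4mf(0)$ and $\mathcal Jf(1)=-mf'(1)-4mf(1)$.

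The points $0$ and $1$ are regular singular points of (4.1), with exponents $\{0,-3\}$ and $\{0,1-m/2\}$. At each of them, the power series recursion gives a one-parameter family of analytic solutions. These two families are lines in the affine plane of solutions on $(0,1)$. They are not parallel, since (4.2) excludes a nonzero homogeneous solution analytic at both ends. So (4.1) has a unique solution $\xi$ analytic on $[0,1]$, and $\xi'(0)=0$.

For $t\le1$ define
$$\chi=t^{3-m}\xi,\qquad \kappa=\lambda t^{m-1}+\tfrac12\big(1-(m+1)t^2\big)\xi+\tfrac12t(1-t^2)\xi'.$$
Then $\chi$ has the required behaviour at $0$, and $\kappa(0)=\xi(0)/2$. Differentiating and using (4.1) gives
$$\kappa'=(m-1)t\xi-\xi'-\lambda t^{m-2}. \tag{4.3}$$
Finally, put
$$L(t)=\big(t+\tfrac12\big)\xi-\tfrac12t\xi',\qquad D(t,c)=\int_0^1(1-s)\,\kappa''\big(t+s(c-t)\big)\,ds.$$

**Lemma 4.1.** *For $3\le m\le6$, the functions $\xi$ and $\kappa$ are positive on $[0,1]$, and*
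$$L(t)-|\kappa'(t)|+\min\{0,D(t,c)\}>0\qquad(0\le t,c\le1). \tag{4.4}$$

We first deduce Proposition 3.1 from this lemma. Put $E(t,c)=t^m(G(t,c)-\lambda)$. We must show that
$$F(t,c_1,c_2):=E(t,c_1)+E(t,c_2)+c_2\kappa(c_1)+c_1\kappa(c_2)\ge0.$$

### 4.2. The range $t\le1$

From (3.1),
$$E=(m-1)t^3\xi-\lambda t^m+\frac{t^3\xi}{c^2}-\frac{3t^2\xi+t^3\xi'}{2c}+\frac c2\big(t^3\xi'-(m-3)t^2\xi\big).$$
Comparing powers of $c$ and using (4.3), this equals
$$E=-c\kappa(t)-t\kappa'(t)(c-t)+(c-t)^2Z(t,c),\qquad Z(t,c)=\frac{t\xi}{c^2}+\frac{\xi-t\xi'}{2c}.$$
Lemma 4.1 gives $\xi>0$ and $L>0$, so $Z\ge L/c\ge L$.

Let $u_i=c_i-t$. By Taylor's formula, $\kappa(c_i)=\kappa(t)+\kappa'(t)u_i+D(t,c_i)u_i^2$. Therefore
$$F=\big[Z(t,c_1)+c_2D(t,c_1)\big]u_1^2+\big[Z(t,c_2)+c_1D(t,c_2)\big]u_2^2+2\kappa'(t)u_1u_2.$$
This is nonnegative by (4.4), and it vanishes when $c_1=c_2=t$.

### 4.3. The range $t\ge1$

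Note that $\kappa(1)=\lambda-\frac m2\xi(1)$ lies in $(0,\lambda)$. For $t\ge1$, put $s=2t-1$ and define
$$Y=\frac{2(\lambda t^m-\kappa(1))}{ms},\qquad A=tY,\qquad\chi=t^{-m}A>0.$$
Then $sY'+2Y=2\lambda t^{m-1}$, where primes still denote $d/dt$. Hence $A(1)=\xi(1)$ and $A'(1)=2\lambda-\xi(1)$. Equation (4.1) gives $\xi'(1)=2\lambda-4\xi(1)$, so $A$ agrees with $t^3\xi$ to first order at $t=1$. Thus $\chi$ is $C^1$.

It suffices to show that $E(t,c)$ is nondecreasing in $t\ge1$, since then $F(t,c_1,c_2)\ge F(1,c_1,c_2)\ge0$. With $z=1/c$ and $W=2A-A'+\frac m2Y$, formula (3.1) becomes
$$E=-\kappa(1)+(1-c)\Big[\frac{z+1}2\,W+(z-1)\Big((z+1)t-\frac m4\Big)Y\Big].$$
Since $(z+1)t\ge2>m/4$, we only need $Y'\ge0$ and $W'\ge0$.

Because $\kappa(1)>0$, we have $Y\le2\lambda t^m/(ms)$. Hence
$$Y'\ge\frac{2\lambda t^{m-1}}s\Big(1-\frac{s+1}{ms}\Big)>0.$$
Using the equation for $Y$ and its derivative, we find
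$$sW'=2\lambda t^{m-1}(s-m+1)+\Big(\big(\tfrac m2+1\big)s+2\Big)Y'.$$
It follows that
$$\frac{sW'}{2\lambda t^{m-1}}\ge s+\frac{3-m}2-\frac1m+\Big(\frac32-\frac3m\Big)\frac1s-\frac2{ms^2}.$$
For $m\le6$ we have $\frac32-\frac3m\le1$, so the right side is increasing in $s\ge1$. At $s=1$ it equals $(m-2)(6-m)/(2m)\ge0$. This proves Proposition 3.1, given Lemma 4.1.

### 4.4. Proof of Lemma 4.1

**The cases $m=3$ and $m=5$.** Take $\lambda=1$.

* For $m=3$: $\xi=\frac12$, $\kappa=\frac14$ and $L=\frac14+\frac t2$.
* For $m=5$: $\xi=\frac18+\frac{t^2}4$, $\kappa=\frac1{16}$ and $L=\frac1{16}+\frac{t(1-t)}8+\frac{t^3}4$.

In both cases $\kappa$ is constant and $L>0$, so (4.4) holds.

For $m=4$ and $m=6$ we compare $\xi$ with an explicit rational function $P$. Define
$$\rho=\mathcal JP+2m\lambda t^{m-3},\qquad Q=(m-1)tP-P'-\lambda t^{m-2},$$
$$L_P=\big(t+\tfrac12\big)P-\tfrac12tP',\qquad D_P(t,c)=\int_0^1(1-s)\,Q'\big(t+s(c-t)\big)\,ds.$$

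**Lemma 4.2.** *Suppose $P$ is analytic on $[0,1]$ and $P'(0)=\rho'(0)=0$. Put*
$$\varepsilon_0=\frac{\|\rho\|}{4m},\qquad\varepsilon_1=\frac{\|\rho'\|}{5m+8},\qquad\varepsilon_2=\Big\|\frac{t^2(\rho'/t)'}{6+(7m+18)t^2}\Big\|.$$
*Then $|\xi-P|\le\varepsilon_0$ and $|\kappa'-Q|\le(m-1)\varepsilon_0+\varepsilon_1$. The left side of (4.4) differs from $L_P-|Q|+\min\{0,D_P\}$ by at most*
$$\varepsilon=\frac{3m}2\varepsilon_0+\frac{m+3}2\varepsilon_1+\frac12\varepsilon_2.$$

*Proof.* Let $\eta=\xi-P$. Then $\mathcal J\eta=-\rho$, so $\|\eta\|\le\varepsilon_0$ by (4.2). The analytic functions $v=\eta'$ and $\omega=(\eta'/t)'$ satisfy
$$(1-t^2)v''+\Big(\frac4t-(m+6)t\Big)v'-\Big(\frac4{t^2}+5m+4\Big)v=-\rho',$$
$$(1-t^2)\omega''+\Big(\frac6t-(m+10)t\Big)\omega'-\Big(\frac6{t^2}+7m+18\Big)\omega=-(\rho'/t)'.$$
Both vanish at $0$; for $\omega$, multiply its equation by $t^2$ and let $t\to0$. The argument used for (4.2) now gives $\|v\|\le\varepsilon_1$ and $\|\omega\|\le\varepsilon_2$.

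Next, $\eta''=\eta'/t+t\omega$ and $|\eta'/t|\le|\eta'(1)|+(1-t)\varepsilon_2$. So $\|\eta''\|\le\varepsilon_1+\varepsilon_2$. By (4.3), $\kappa'-Q=(m-1)t\eta-\eta'$. Consequently
$$|L-L_P|\le\tfrac32\varepsilon_0+\tfrac12\varepsilon_1,\qquad|\kappa'-Q|\le(m-1)\varepsilon_0+\varepsilon_1,$$
$$|D-D_P|\le\tfrac12\big((m-1)\varepsilon_0+m\varepsilon_1+\varepsilon_2\big).$$
These three bounds sum to $\varepsilon$. ∎

Below, $0\le t\le1$ and $q=1/(1+t)$.

**The case $m=4$.** Take
$$\lambda=\frac{801}{368},\qquad P=\frac{295}{544}-\frac9{68}t^2+\frac3{92}t^3+t^2q.$$

*The error.* From $\mathcal J(t^2)=10-34t^2$, $\mathcal J(t^3)=18t-46t^3$ and $\mathcal J(t^2q)=10-18t-6t^2q$, we get
$$\rho=-\tfrac32t^2(1-t)^2q,\qquad\rho'=-\tfrac32t(1-t)(2-3t-3t^2)q^2,\qquad(\rho'/t)'=-\tfrac92+6q^2+12q^3.$$
Thus $\|\rho\|\le\frac3{32}$ and $\|\rho'\|\le\frac34$. Since $tq^2\le\frac14$ and $tq^3\le\frac4{27}$, we have $|t(\rho'/t)'|\le3.3$. Also $t/(6+46t^2)\le\frac1{33}$. Hence
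$$\varepsilon_0<0.006,\qquad\varepsilon_1<0.027,\qquad\varepsilon_2\le0.1,\qquad\varepsilon<0.19.$$

*The main term.* We have
$$Q=-\frac{59}{544}t+\frac{267}{368}t^2-\frac{27}{68}t^3+\frac9{92}t^4-t^3q^2,$$
$$Q'=-\frac{59}{544}+t\Big[\frac{267}{184}-\frac{81}{68}t+\frac9{23}t^2-t(3+t)q^3\Big].$$
The quadratic in the bracket is at least $0.65$. Moreover $t(3+t)q^3\le0.6$, because
$$0.6(1+t)^3-t(3+t)=0.6(1-t)^2+0.2t^2+0.6t^3.$$
So $Q'\ge-0.11$, which gives $Q\ge-0.11t$ and $D_P\ge-0.055$. Using $q^2\ge\frac14$ and $t^4\le t^3$, we also have
$$Q\le t(-0.108+0.726t-0.549t^2)\le0.14t.$$

Next, $P\ge P(0)>0.54$, and
$$P-tP'=P(0)+\tfrac9{68}t^2-\tfrac3{46}t^3-t^2q^2\ge P(0)-\tfrac t4.$$
Hence $L_P=tP+\frac12(P-tP')\ge0.27+0.41t$. Altogether,
$$L_P-|Q|+\min\{0,D_P\}\ge0.215>\varepsilon,$$
which proves (4.4).

Finally, $\xi\ge P-\varepsilon_0>0$. Since $\kappa(0)>0.26$ and $\kappa'>-0.16$, we have $\kappa>0$.

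**The case $m=6$.** Take
$$\lambda=\frac{481}{24},\qquad P=\frac{37}{138}+2t+\frac{t^2}{23}+4t^3+q^2.$$

*The error.* From $\mathcal J(t^2)=10-46t^2$, $\mathcal J(t^3)=18t-60t^3$ and $\mathcal J(2t+q^2)=-68t+8q-2q^2$, we get
$$\rho=\tfrac12t^3(1-t)^2q^2,\qquad\rho'=\tfrac12t^2(1-t)(3-4t-3t^2)q^3,$$
$$\rho''=t(3-12t+2t^2+8t^3+3t^4)q^4,\qquad(\rho'/t)'=\tfrac32-4t(4+t)q^4.$$

* The maximum of $\rho$ is at $t=(\sqrt{13}-2)/3$, and it is less than $0.0071$.
* By Descartes' rule, the quartic in $\rho''$ has at most two positive roots. They lie in $(0.278,0.279)$ and $(0.799,0.8)$. Evaluating $\rho'$ there gives $\|\rho'\|<0.024$.
* The function $4t(4+t)q^4$ increases from $0$ to a maximum below $1.84$ at $t=(\sqrt{33}-5)/2$, and then decreases to $\frac54$. At $t=0.2$ it exceeds $1.6$. So $|(\rho'/t)'|$ is at most $1.5$ on $[0,0.2]$ and at most $0.34$ on $[0.2,1]$.

Hence
$$\varepsilon_0<0.0003,\qquad\varepsilon_1<0.0007,\qquad\varepsilon_2<0.0072,\qquad\varepsilon<0.01.$$

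*The main term.* We have
$$L_P=\frac{37}{276}+\frac{37}{138}t+\frac{91}{46}t^2-\frac{91}{23}t^3+4t^4+q+\frac{q^2}2-q^3,$$
$$Q=-2+\frac{173}{138}t-2t^2+\frac5{23}t^3-\frac{t^4}{24}+5q-5q^2+2q^3.$$
Since $5-15q+12q^2\le2$ and $q^3\le1-\frac78t$,
$$Q''=-4+\tfrac{30}{23}t-\tfrac12t^2+2q^3(5-15q+12q^2)\le\big(\tfrac{30}{23}-\tfrac72\big)t\le0.$$
So $Q$ is concave, and $D_P(t,c)\ge D_P(t,1)$.

The operator $f\mapsto\int_0^1(1-s)f(t+s(1-t))\,ds$ sends $1,\ t,\ t^2,\ t^3,\ q^3,\ q^4$ respectively to
$$\frac12,\quad\frac{2t+1}6,\quad\frac{3t^2+2t+1}{12},\quad\frac{4t^3+3t^2+2t+1}{20},\quad\frac{q^2}4,\quad\frac{q^3}6+\frac{q^2}{24}.$$
By convexity, it sends $q^2$ to at most $\frac{q^2}3+\frac1{24}$. Applying it to $Q'$ gives
$$D_P(t,c)\ge D_0(t):=-\frac{93}{460}-\frac{571}{460}t+\frac{127}{920}t^2-\frac{t^3}{30}+\frac7{12}q^2-q^3.$$
Since $\frac7{12}q^2-q^3\le\frac1{48}$, we have $D_0<0$. It therefore suffices to prove
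$$L_P-|Q|+D_0>0.01. \tag{4.5}$$

Adding the formulas above and rounding each coefficient down,
$$\begin{aligned}L_P+Q+D_0&\ge-2.069+0.28t+0.116t^2-3.773t^3+3.958t^4+6q-3.917q^2\\&=0.01+q^2\big(0.004+t\,p(t)\big),\end{aligned}$$
where
$$p(t)=2.122-1.403t-3.261t^2-3.472t^3+4.143t^4+3.958t^5.$$
Polynomial division gives the exact identity
$$\begin{aligned}p(t)={}&(t-0.72)^2\big(3.958t^3+9.84252t^2+8.6494016t+4.091775936\big)\\&+0.0053075584\,t+0.0008233547776.\end{aligned}$$
So $p>0$, and (4.5) holds wherever $Q\le0$.

The function $Q$ is concave, with $Q(0)=0$, $Q'(0)=\frac{35}{138}$ and $Q(\frac13)<0$. Thus $Q(t)>0$ implies $t<\frac13$ and $2Q(t)\le0.51t$. For $t\le\frac13$ we have $p\ge1.16$, so $q^2t\,p(t)\ge0.65t$. Hence (4.5) also holds where $Q>0$. This proves (4.4).

Finally, $\xi\ge P-\varepsilon_0>0$. Concavity gives $Q\ge tQ(1)\ge-1.08t$, so $\kappa'\ge-1.08t-0.003$. Since $\kappa(0)>0.63$, we have $\kappa>0$.

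This completes the proofs of Lemma 4.1, Proposition 3.1 and Theorem A. ∎

**Remark 4.3.** For $m=7$ and $\lambda=1$, the solution of (4.1) is $\xi=(5+14t^2+26t^4)/156$. It gives $\kappa(1)=-1/104$. Since (3.4) requires $\kappa\ge0$, this construction does not apply when $n=8$.

## 5. Proof of Theorem B

We use the conformal metric whose geodesics, on the ball, are orbits of the harmonic oscillator. For earlier uses of conformal metrics in Myers-type estimates, see Shen and Ye [8].

Let $u$ solve $\Delta u=-n$ in $M$ with $u=0$ on $\Sigma$. We need the standard bounds
$$0\le u\le\tfrac12,\qquad\partial_\nu u\ge-1 \tag{5.1}$$
(compare Payne [6] for plane domains). To prove them, let $\delta=d(\cdot,\Sigma)$. By [5], either $M$ is the unit ball, where $u=\delta-\delta^2/2$, or $\delta<1$ everywhere. In the latter case, Laplacian comparison for the distance to the boundary gives $\Delta\delta\le-m/(1-\delta)$ in the support sense. Hence $\Delta(\delta-\delta^2/2)\le-n$. In both cases $0\le u\le\delta-\delta^2/2$, which implies (5.1).

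For $\sigma>1$, put
$$V^2=\sigma^2+2u,\qquad\tilde g=V^2g.$$
The principal curvatures of $\Sigma$ for $\tilde g$ are at least $\sigma^{-1}(1-\sigma^{-2})>0$. So Section 2 applies.

**Comparison along a geodesic.** Let $\gamma$ be a minimizing $\tilde g$-geodesic starting at any point of $M$, with $|\gamma'|=V$. Near each interior point of $\gamma$, the lengths of nearby geodesics from $\gamma(0)$ define a smooth function $S$ with $|\nabla S|=V$ and $\nabla S=\gamma'$.

Along $\gamma$, put $h=\Delta S=j'/j$ and $a=V'/V$, where primes now denote $d/d\tau$. The Hessian of $S$ in the unit direction $\gamma'/V$ equals $a$. Since $\frac12\Delta|\nabla S|^2=-n$, Bochner's formula gives
$$h'+a^2+\frac{(h-a)^2}m+n\le0.$$
With $\phi=\sin\tau$, completing squares yields
$$(\phi^2h)'\le n(\phi'^2-\phi^2)-(\phi'-a\phi)^2.$$
As $\phi^2h\to0$ when $\tau\to0$, integration gives
$$h\sin^2\tau\le n\sin\tau\cos\tau-\int_0^\tau V^2\big((\phi/V)'\big)^2. \tag{5.2}$$

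**Diameter.** Inequality (5.2) is false at $\tau=\pi$, so $\gamma$ has duration at most $\pi$. By (5.1), its $g$-length is at most $\pi\sqrt{\sigma^2+1}$. Letting $\sigma\downarrow1$ gives $\operatorname{diam}M\le\sqrt2\,\pi$.

**Area.** For $n\le4$ the sharp bound holds, by Gauss–Bonnet, [10] and Theorem A. So assume $n\ge5$.

Put $I(\tau)=\int_0^\tau V^{-2}$. By Cauchy–Schwarz, the integral in (5.2) is at least $\phi^2/(V^2I)$. Therefore
$$h\le n\cot\tau-I'/I. \tag{5.3}$$
Thus $jI/\sin^n\tau$ is nonincreasing. If $\gamma$ starts at $x\in\Sigma$, its limit at $\tau=0$ is $\sigma^{n-2}$. Since $I\ge\tau/(2\sigma^2)$, we obtain
$$j\le2\sigma^n\sin^{n-1}\tau. \tag{5.4}$$

Let $\tau(y)$ be the duration of the minimizing chord from $x$ to $y$. Put $b=n\cot\tau(y)$ if $\tau(y)<\pi/2$, and $b=0$ otherwise. Applying (5.3) to the upper supports $S_{y,\varepsilon}$ shows that Lemma 2.1 holds with this $b$. By (5.1),
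$$\sigma^2+V\partial_\nu V\ge\sigma^2-1=:\beta.$$

Now integrate (2.2) over $\Sigma$. By (2.1), its right side is $O(d(x,y)^{-2})$, which is integrable, and a cutoff at $x$ produces an error $O(\varepsilon^{m-2})$. We get
$$(n-2)|\Sigma|\le\int_\Sigma\Big(\frac bw-\frac\beta{w^2}\Big)\le\frac4{27\beta^2}\int_\Sigma b^3w.$$
The second inequality follows by maximizing $b/w^2-\beta/w^3$ over $w>0$. By Lemma 2.2 and (5.4),
$$\int_\Sigma b^3w\le\sigma^nn^3\,|\mathbb S^m|\max_{[0,\pi/2]}\cos^3\tau\,\sin^{n-4}\tau\le\sigma^nn^3\Big(\frac3{n-1}\Big)^{3/2}|\mathbb S^m|.$$
Choose $\beta=4/n$, so that $\sigma^n\le e^2$. Then, for $n\ge5$,
$$\frac{|\Sigma|}{|\mathbb S^{n-1}|}\le\frac{3^{3/2}e^2}{108}\cdot\frac{n^5}{(n-2)(n-1)^{3/2}}\le n^{5/2}.\qquad∎$$
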